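# Estimating sparse interaction models under arbitrary dependence using sparsity inducing priors and sequential denoising

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regression functions of many exposures are often modeled as sums of a few smooth components, each involving a few variables. The minimax rate for these models is known when the exposures are independent, or when their joint density obeys bounds that do not depend on the dimension. Measured exposures seldom meet either condition, and the rate under general dependence has remained open. Dependence lets components reinforce one another, and it lets their sum be large in regions that the sample never reaches. We determine the minimax rate over all exposure distributions for sums of $k$ components of order $r$ and smoothness $\alpha$. The result is sharp up to constants for every $\alpha\ne r/2$, and up to a logarithmic factor at $\alpha=r/2$. It is attained by an estimator that denoises the outcomes with a spike and slab prior on spline components and then fits them sequentially, without knowing $k$, $\alpha$ or the exposure distribution. We find that dependence is costless for a moderate number of smooth components, while consistency under all designs requires $k=o(\sqrt n)$.

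## 1 Introduction

Studies of environmental mixtures relate an outcome to many exposures whose effects may be nonlinear and may interact. Antonelli et al. (2017) proposed a convenient representation for this setting. The regression function is a sum of components, each a tensor-product spline in a subset of the exposures. No subset is nested in another, and a spike and slab prior selects the subsets. That paper develops the model and a sampler, but does not study estimation risk.

Exposures in such studies are strongly dependent, since they often share a source. Sharp theory for additive and interaction models largely excludes this situation. This leaves a basic question: how accurately can a sparse interaction model be estimated when nothing is assumed about the joint distribution of the covariates?

### 1.1 Review of statistical literature

Stone (1985, 1994) obtained optimal rates in fixed dimension for designs with a density bounded above and below. In high dimensions, Meier et al. (2009), Koltchinskii & Yuan (2010) and Tan & Zhang (2019) derived fast rates under compatibility conditions, which limit the dependence between components.

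For $k$ univariate components chosen among $p$ independent covariates, Raskutti et al. (2012) established the minimax rate
$$k\,n^{-2\alpha/(2\alpha+1)}+\frac{k\log(p/k)}{n}.$$
They raised correlated covariates and multivariate components as directions for further work. Multivariate components were treated by Dalalyan et al. (2014) in white noise, and by Yang & Tokdar (2015) under bounds on the design density and on the overlap between components. Bhattacharya et al. (2024) allowed a diverging dimension, again under conditions on the design. Most recently, Ferrere et al. (2026) studied additive regression under unknown dependent designs whose density is bounded above and below uniformly in the dimension. They list the relaxation of these bounds, and the extension to sparse interaction models, as open.

Two kinds of results avoid design conditions. Suzuki (2012) bounded the in-sample error of a sparse Gaussian process prior, which says nothing about new exposure profiles. Guedj & Alquier (2013) and Rakhlin et al. (2017) bounded the out-of-sample error, with constants that depend on a uniform bound for the whole regression function. A sum of $k$ components can be as large as $k$, so these bounds lose polynomial factors in $k$.

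### 1.2 Our contribution

We find the minimax rate over all designs. Let $\sigma\le1$ be the noise level, and put
$$P=\binom pr,\qquad \Lambda=\log\frac{eP}{k},\qquad \gamma=\frac{2\alpha}{2\alpha+r}.$$
For $\alpha\neq r/2$ the rate is
$$\rho=k\Big(\frac{\sigma^2}{n}\Big)^{\gamma}+k^2\Big(\frac{\sigma^2}{k^2n}\Big)^{\gamma}+k^2n^{-2\alpha/r}+k^2\min\Big\{1,\frac{\Lambda}{n}\Big\}.\tag{1}$$
The first term is the familiar one. The second comes from components that reinforce one another. The last two do not involve $\sigma$, and measure the cost of extrapolation.

Our estimator uses the representation of Antonelli et al. (2017) as a prior, whose role is to denoise the outcomes. The main new step shows that any Bayesian predictive density yields a denoised outcome with squared error at most a constant times the Kullback–Leibler loss of that density. No boundedness is needed and no logarithm is lost. A second procedure, which is optimal for noiseless data, then fits the denoised outcomes. The costs of noise and of extrapolation therefore add, where earlier arguments multiply them.

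Section 2 states the problem and Section 3 defines the estimator. Section 4 gives its properties, and Section 5 gives the matching lower bound and its consequences. Section 6 discusses limitations. All proofs are in the Appendix.

## 2 Interaction models with dependent exposures

We observe independent pairs $(X_t,Y_t)$, $t=1,\dots,n$, with
$$X_t\sim Q,\qquad Y_t\mid X_t\sim N\big(f(X_t),\sigma^2\big).$$
Here $Q$ is any probability measure on $[0,1]^p$, and $\sigma\in(0,1]$ is known. The interaction order $r\ge1$ is fixed, and $p\ge2r$.

A function lies in the Hölder ball $\mathcal H^\alpha$ if its partial derivatives of orders $0,\dots,\lceil\alpha\rceil-1$ are bounded by one, and those of the top order are Hölder with exponent $\alpha-\lceil\alpha\rceil+1$ and constant one. For $1\le k\le P$, let $\mathcal F(k,\alpha)$ consist of all sums of at most $k$ components,
$$f(x)=\sum_h f_h(x_{A_h}),\qquad f_h\in\mathcal H^\alpha,\qquad |A_h|\le r,$$
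where no $A_h$ is contained in another. The sets may otherwise overlap freely. With $\|\cdot\|_Q$ denoting the $L^2(Q)$ norm, the quantity of interest is
$$\mathcal R=\inf_{\hat f}\ \sup_Q\ \sup_{f\in\mathcal F(k,\alpha)}E\|\hat f-f\|_Q^2 .$$
Throughout, $c$ and $C$ denote positive constants that depend only on $r$, $\alpha$ and the bound $\bar\alpha$ introduced in Section 3.

### 2.1 Preliminary analyses

Two examples with $r=\sigma=1$ show why the rate for independent exposures cannot persist. First, let all exposures coincide. The problem becomes univariate regression over a Hölder ball of radius $k$, with risk of order $k^{2/(2\alpha+1)}n^{-\gamma}$. This exceeds $kn^{-\gamma}$ when $\alpha<1/2$.

Next, take two groups of $k$ exposures and a uniform variable $Z$. Exposures in the first group equal $Z$. Those in the second group also equal $Z$, except on an event of probability $1/(2n)$, where they equal $1-Z$. The two group sums are at squared distance $k^2/(6n)$, yet with probability at least $1/2$ they agree on the entire sample. Neither smoothness nor low noise helps. Shamir (2015) used rare events in a similar way for linear prediction.

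## 3 Model formulation

Fix an upper bound $\bar\alpha\ge\alpha$. At resolution $\ell\ge0$, partition $[0,1]^r$ into cubes of side $2^{-\ell}$. For each cube, with lower corner $a$, take the functions
$$\prod_{i=1}^r\{2^\ell(x_i-a_i)\}^{\nu_i},\qquad 0\le\nu_i<\lceil\bar\alpha\rceil,$$
set to zero outside the cube. Call these tensor-product splines $b_{\ell j}$, $j=1,\dots,d_\ell$, where $d_\ell=c_02^{\ell r}$ and $c_0=\lceil\bar\alpha\rceil^r$. They take values in $[0,1]$, and at most $c_0$ of them are nonzero at any point.

### 3.1 Prior choice

Following Antonelli et al. (2017), we model the regression function as
$$\sum_{A\in\mathcal A}\ \sum_{\ell=0}^J\ \sum_{j=1}^{d_\ell}\beta_{A\ell j}\,b_{\ell j}(x_A),$$
where $\mathcal A$ is a family of distinct $r$-element sets. Each component contains all lower-order effects of its variables. The prior is as follows.

1. The size of $\mathcal A$ is uniform on $\{1,\dots,P\}$. Given its size, $\mathcal A$ is uniform.
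2. The resolution has $\Pr(J=j)=2^{-j-1}$ for $j\geq0$.
3. The slab variances $v_\ell$ are independent, with $\Pr(v_\ell=2^a)=2^{-|a|}/3$ for $a\in\mathbb Z$.
4. Given these choices, the $\beta_{A\ell j}$ are independent $N(0,v_\ell)$ variables.

Let $q_t$ be the posterior predictive density of $Y_t$, given $X_t$ and the first $t-1$ observations.

### 3.2 Denoising the outcomes

Write $\phi_\mu$ for the $N(\mu,\sigma^2)$ density, and let $H^2(q,q')=\int(\sqrt q-\sqrt{q'})^2$. For a density $q$, let $g$ be the smallest minimizer of $\mu\mapsto H(q,\phi_\mu)$, a minimum Hellinger fit in the sense of Beran (1977). A minimizer exists because $\int\sqrt{q\phi_\mu}$ is positive, continuous in $\mu$, and vanishes at infinity. Define
$$\varepsilon=H^2(q,\phi_g),\qquad \tau=\sqrt{2\log(2/\varepsilon)},$$
$$D_q(y)=g+\operatorname{sign}(y-g)\,\big(|y-g|-\sigma\tau\big)_+ ,$$
with $\tau=\infty$ if $\varepsilon=0$. The denoised outcome is $\widetilde Y_t=D_{q_t}(Y_t)$.

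This is soft thresholding around $g$. The threshold is high when the predictive density is nearly a single Gaussian, and low when the posterior is uncertain.

### 3.3 Prediction at new exposures

For a nonzero function $\theta$ on a finite set, with $\mathbb E$ denoting the uniform average over that set, define
$$\Psi(\theta)=\min_{V>0}V\,\mathbb E\,e^{\theta^2/V},\qquad G(\theta)=2\theta\,e^{\theta^2/V_\theta},$$
where $V_\theta$ is the minimizer. Put $\Psi(0)=0$ and $G(0)=0$.

Let $L=\lceil r^{-1}\log_2n\rceil$. For $0\le\ell\le L$, let $\Omega_\ell$ be the set of pairs $(A,\omega)$ with $|A|=r$ and $\omega\in\{-1,1\}^{d_\ell}$. Each $x\in[0,1]^p$ defines a function on $\Omega_\ell$,
$$\varphi_{\ell,x}(A,\omega)=c_0^{-1}\sum_j\omega_jb_{\ell j}(x_A)\in[-1,1].$$
The resolutions receive weights
$$w_\ell=\frac1{(\ell+1)^2}+\frac1{(L-\ell+1)^2}+\frac1{L+1},\qquad W=33\sum_{\ell=0}^L w_\ell\le165.$$
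Starting from $\theta_{\ell,1}=0$, compute for $t=1,\dots,n$
$$u_t(x)=\sum_{\ell=0}^Lw_\ell\,\mathbb E\big[G(\theta_{\ell,t})\,\varphi_{\ell,x}\big],\qquad s_t=\frac{\widetilde Y_t-u_t(X_t)}{2W},$$
$$\theta_{\ell,t+1}=\theta_{\ell,t}+s_t\,\varphi_{\ell,X_t}.$$
The estimator is $\hat f=n^{-1}\sum_{t=1}^nu_t$. Its only inputs besides the data are $r$, $\sigma$ and $\bar\alpha$.

This recursion combines known ideas. It is a least mean squares update in a non-Euclidean geometry (Cesa-Bianchi et al., 1996; Kivinen et al., 2006). The potential is modeled on that of Chaudhuri et al. (2009), and the sum over resolutions is a form of online chaining (Gaillard & Gerchinovitz, 2015).

## 4 Properties of the prior and the estimator

We first bound the cumulative predictive loss of the prior. Let $\kappa_t=\mathrm{KL}(\phi_{f(X_t)}\,\|\,q_t)$ and $\bar n=n/\sigma^2$.

*Lemma 4.1:* Let $\alpha\ne r/2$. For every $f\in\mathcal F(k,\alpha)$ and every fixed design $X_1,\dots,X_n$,
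$$\sum_{t=1}^nE\kappa_t\le C\big\{k\,\bar n^{1-\gamma}+(k^2\bar n)^{1-\gamma}+k\Lambda\big\}.$$
For $\alpha=r/2$ the bound holds with an additional factor $\log(2k)$.

The proof, in Appendix B, uses the chain rule as in Yang & Barron (1999), and the Gaussian calculation of Seeger et al. (2008). It relies on slab variances that are held above their natural size $2^{-2\ell\alpha}$ at fine resolutions. Errors that are negligible in one component may add up over $k$ dependent components, and this floor lets the prior absorb them.

A bound on $\kappa_t$ does not control the squared error of a prediction made before $Y_t$ is seen. A bimodal predictive density can have small loss while its modes are arbitrarily far apart. It does control the error of the denoised outcome.

*Lemma 4.2:* For every density $q$ and every $\mu\in\mathbb R$, if $Y\sim N(\mu,\sigma^2)$, then
$$E\{D_q(Y)-\mu\}^2\le33\,\sigma^2\,\mathrm{KL}(\phi_\mu\,\|\,q).$$

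Appendix C proves this from the risk bound for soft thresholding of Donoho & Johnstone (1994). The next result, proved in Appendix D, is deterministic.

*Lemma 4.3:* Let $\alpha\ne r/2$. For every $f\in\mathcal F(k,\alpha)$ and arbitrary sequences $X_t$ and $\widetilde Y_t$,
$$\sum_{t=1}^n\{u_t(X_t)-f(X_t)\}^2\le4\sum_{t=1}^n\{\widetilde Y_t-f(X_t)\}^2+Ck^2\big(\Lambda+n^{1-2\alpha/r}\big).$$
For $\alpha=r/2$ the bound holds with $\log^2(2n)$ in place of $n^{1-2\alpha/r}$.

Together the three lemmas give the risk bound.

*Theorem 4.4:* Let $\alpha\le\bar\alpha$ and $\alpha\neq r/2$. For all $n$, $p$, $k$, $\sigma$, $Q$ and $f\in\mathcal F(k,\alpha)$,
$$E\|\hat f-f\|_Q^2\le C\Big\{k\Big(\frac{\sigma^2}{n}\Big)^{\gamma}+k^2\Big(\frac{\sigma^2}{k^2n}\Big)^{\gamma}+k^2n^{-2\alpha/r}+\frac{k^2\Lambda}{n}\Big\}.$$
For $\alpha=r/2$ the bound holds with an additional factor $\log^2(2kn)$.

## 5 Analysis of the minimax rate

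None of the four terms can be improved.

*Theorem 5.1:* Let $\rho$ be given by (1). For all $n\geq1$, $p\ge2r$, $1\le k\le P$ and $0<\sigma\le1$,
$$c\rho\le\mathcal R\le C\rho\quad\text{if }\alpha\ne r/2,$$
$$c\rho\le\mathcal R\le C\rho\log^2(2kn)\quad\text{if }\alpha=r/2.$$
The lower bound remains valid if $Q$ is known to the statistician and every exposure has a uniform marginal distribution.

The proof is in Appendix E. The last sentence of the theorem shows that unusual marginals and ignorance of $Q$ are not the source of the difficulty. We now take $\sigma=1$ and describe the two regimes.

### 5.1 Smooth components

When $\alpha>r/2$, the second and third terms of (1) are dominated by the others, and
$$\mathcal R\asymp k\,n^{-2\alpha/(2\alpha+r)}+k^2\min\{1,\Lambda/n\}.$$
If $k\Lambda\le n^{r/(2\alpha+r)}$, this is the rate for independent exposures, and arbitrary dependence costs only a constant factor. In general, the usual price $k\Lambda/n$ of variable selection is multiplied by $k$. Uniformly consistent estimation is possible exactly when $k^2\Lambda=o(n)$.

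For the full additive model, with $r=1$ and $k=p$, the rate is $p\,n^{-2\alpha/(2\alpha+1)}+p^2/n$.

### 5.2 Rough components

When $\alpha<r/2$, the second term of (1) dominates the first. The cost of noise grows like $k^{2r/(2\alpha+r)}$, which is faster than linear in $k$. Uniformly consistent estimation is possible exactly when $k=o(n^{\alpha/r})$ and $k^2\Lambda=o(n)$. This regime includes Lipschitz three-way interactions.

## 6 Discussion

We have characterized the risk of sparse interaction models without any condition on the exposure distribution. The risk is the sum of a denoising cost and an extrapolation cost. A prior on spline components attains the first, and Lemma 4.2 keeps it separate from the second. That lemma holds for any predictive density, so it may be useful for other function classes with a large range.

Several questions remain. At $\alpha=r/2$ our bounds differ by a logarithmic factor, and the constants in the upper bound deteriorate as $\alpha$ approaches this value. We assume Gaussian noise of known variance, a fixed order $r$, and a common smoothness bound. The estimator averages over exponentially many models, and we make no claim of computational efficiency. Finally, the theorem concerns the regression function. Under arbitrary dependence the individual components need not be identifiable.

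## Appendix A. Representation of the function class

The subsets of $\{1,\dots,p\}$ can be partitioned into saturated chains, each running from some size $s$ to size $p-s$ (de Bruijn et al., 1951). Since $p\ge2r$, the chain through a set of size at most $r$ contains an $r$-element superset of it. Non-nested sets lie on different chains. After adding zero components, every $f\in\mathcal F(k,\alpha)$ is therefore a sum of exactly $k$ functions $f_h\in\mathcal H^\alpha$ on distinct $r$-element sets $A_1,\dots,A_k$.

Let $T_\ell f_h$ equal, on each cube of resolution $\ell$, the Taylor polynomial of $f_h$ of degree $\lceil\alpha\rceil-1$ at the lower corner. Set $T_{-1}f_h=0$. Taylor's theorem gives $\|f_h-T_\ell f_h\|_\infty\le C2^{-\ell\alpha}$.

On each cube of resolution $\ell$, the difference $T_\ell f_h-T_{\ell-1}f_h$ is thus a polynomial bounded by $C2^{-\ell\alpha}$. By equivalence of norms on polynomials of bounded degree, it equals $\sum_j\beta^*_{h\ell j}b_{\ell j}$ with
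$$|\beta^*_{h\ell j}|\le C_12^{-\ell\alpha}.\tag{2}$$
For every $J\geq0$, the truncation $f^J(x)=\sum_h\sum_{\ell\le J}\sum_j\beta^*_{h\ell j}b_{\ell j}(x_{A_h})$ satisfies
$$\|f-f^J\|_\infty\le Ck2^{-J\alpha}.\tag{3}$$

## Appendix B. Proof of Lemma 4.1

Let $\mathbf f=(f(X_t))_{t\le n}$. By the chain rule, $\sum_tE\kappa_t$ is the divergence of $N(\mathbf f,\sigma^2I)$ from the prior marginal law of the outcomes. That law is a mixture of Gaussians. The divergence is therefore at most the divergence from any one Gaussian in the mixture, plus the logarithm of the reciprocal of its weight.

**Choice of the Gaussian.** Take $\mathcal A=\{A_1,\dots,A_k\}$ and
$$J=\Big\lceil\frac{\log_2(k^2\bar n)}{2\alpha+r}\Big\rceil,\qquad z_\ell=\bar n\,2^{-\ell(2\alpha+r)},\qquad v_\ell^*=2^{-2\ell\alpha}\max\{1,z_\ell^{-1/2}\}.$$
Let $v_\ell$ be the power of two in $[v^*_\ell,2v_\ell^*)$. Since $\bar n\ge1$, we have $2^{-2\ell\alpha}\le v_\ell^*\le2^{\ell r/2}$. The logarithm of the reciprocal weight is then at most
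$$\log P+\log\binom Pk+C(J+1)^2\le2k\Lambda+C(k^2\bar n)^{1-\gamma}.$$

**Divergence from this Gaussian.** Let $B_{h\ell}$ be the $n\times d_\ell$ matrix with entries $b_{\ell j}(X_{t,A_h})$, and let $K=\sum_{h,\ell}v_\ell B_{h\ell}B_{h\ell}^\top$. The chosen Gaussian is $N(0,\sigma^2I+K)$. Twice the divergence from it is at most
$$\mathbf f^\top(\sigma^2I+K)^{-1}\mathbf f+\log\det(I+K/\sigma^2),$$
because the remaining term, $\operatorname{tr}\{\sigma^2(\sigma^2I+K)^{-1}\}-n$, is nonpositive.

The quadratic form equals
$$\min_\beta\Big\{\sigma^{-2}\Big\|\mathbf f-\sum_{h,\ell}B_{h\ell}\beta_{h\ell}\Big\|^2+\sum_{h,\ell}\frac{\|\beta_{h\ell}\|^2}{v_\ell}\Big\}.$$
Substituting $\beta^*$ and using (2) and (3) bounds it by
$$C(k^2\bar n)^{1-\gamma}+Ck\sum_{\ell\le J}2^{\ell r}\min\{1,\sqrt{z_\ell}\}.$$

The map $K\mapsto\log\det(I+K)$ is subadditive on positive semidefinite matrices. Each $B_{h\ell}B_{h\ell}^\top$ has rank at most $d_\ell$ and trace at most $c_0n$. By concavity of the logarithm,
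$$\log\det(I+K/\sigma^2)\le k\sum_{\ell\le J}d_\ell\log\big(1+\bar nv_\ell2^{-\ell r}\big)\le k\sum_{\ell\le J}d_\ell\log\big(1+2\max\{z_\ell,\sqrt{z_\ell}\}\big).$$

**Summation over resolutions.** A resolution with $z_\ell\ge1$ contributes at most $Ck2^{\ell r}(1+\log z_\ell)$. The sum of these contributions is at most a constant times the last one, and hence at most $Ck\bar n^{1-\gamma}$.

A resolution with $z_\ell<1$ contributes at most
$$Ck2^{\ell r}\sqrt{z_\ell}=Ck\sqrt{\bar n}\,2^{\ell(r/2-\alpha)}.$$
There are three cases.

- If $\alpha>r/2$, the terms decrease geometrically and sum to at most $Ck\bar n^{1-\gamma}$.
- If $\alpha<r/2$, they increase geometrically up to $\ell=J$ and sum to at most $C(k^2\bar n)^{1-\gamma}$.
- If $\alpha=r/2$, there are at most $C\log(2k)$ terms, each at most $Ck\sqrt{\bar n}=Ck\bar n^{1-\gamma}$.

Adding the bounds proves the lemma. ∎

## Appendix C. Proof of Lemma 4.2

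By rescaling, assume $\sigma=1$. Put $\kappa=\mathrm{KL}(\phi_\mu\|q)$ and $\delta=\mu-g$.

Let $R(\delta)$ be the risk of soft thresholding at level $\tau$ for an $N(\delta,1)$ observation. Then
$$R(\delta)\le e^{-\tau^2/2}+\min\{\delta^2,1+\tau^2\}$$
(Donoho & Johnstone, 1994). Indeed, $R$ is even, $R(0)\le e^{-\tau^2/2}$ and $R(\infty)=1+\tau^2$, while $R'(\delta)=2\delta\Pr(|N(\delta,1)|\le\tau)\in[0,2\delta]$ for $\delta\ge0$. With our choice of $\tau$,
$$E\{D_q(Y)-\mu\}^2\le\varepsilon/2+\min\{\delta^2,1+\tau^2\}.\tag{4}$$

Jensen's inequality gives $\int\sqrt{\phi_\mu q}\ge e^{-\kappa/2}$, and hence $H^2(\phi_\mu,q)\le\kappa$. The definition of $g$ then gives $\varepsilon\le\kappa$. It remains to bound the minimum in (4) by $32\kappa$.

Suppose $\kappa\le1/4$. By the triangle inequality,
$$2(1-e^{-\delta^2/8})=H^2(\phi_\mu,\phi_g)\le4\kappa.$$
Thus $\delta^2\le-8\log(1-2\kappa)\le32\kappa$.

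Suppose $\kappa>1/4$. By the Cauchy–Schwarz inequality,
$$e^{-\kappa/2}\le\int\sqrt{\phi_\mu q}\le\int\sqrt{\phi_\mu\phi_g}+H(q,\phi_g)=e^{-\delta^2/8}+\sqrt\varepsilon .$$
One of the last two terms is at least $e^{-\kappa/2}/2$. If it is the first, then $\delta^2\le4\kappa+8\log2\le27\kappa$. If it is the second, then $1+\tau^2\le2\kappa+1+6\log2\le23\kappa$. ∎

## Appendix D. Proofs of Lemma 4.3 and Theorem 4.4

### D.1 Two properties of the potential

Let $\pi$ be the uniform distribution on the underlying finite set. We claim that for $|\varphi|\le1$, $s\in\mathbb R$ and any distribution $\eta$,
$$\Psi(\theta+s\varphi)\le\Psi(\theta)+s\,\mathbb E[G(\theta)\varphi]+33s^2,\tag{5}$$
$$(E_\eta\theta)^2\le\Psi(\theta)\{1+\mathrm{KL}(\eta\|\pi)\}.\tag{6}$$
For $\theta=0$, (6) is trivial and (5) follows by taking $V=s^2$.

Otherwise let $V=V_\theta$ and $y=\theta^2/V$. The first-order condition for $V$ is $\mathbb E[(1-y)e^y]=0$. Since $(2-y)e^y\le e$,
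$$\mathbb E[ye^y]=\mathbb E[e^y]=\mathbb E[(2-y)e^y]\le e.\tag{7}$$

To prove (5), set
$$y'=\frac{(\theta+s\varphi)^2}{V+s^2},\qquad\Delta=\frac{2s\theta\varphi+s^2\varphi^2}{V+s^2}.$$
Clearly $y'\le y+\Delta$, and the Cauchy–Schwarz inequality gives $y'\le y+1$. Hence
$$e^{y'}\le e^{y+\min\{1,\Delta\}}\le e^y(1+\Delta+\Delta^2).$$
Also $(V+s^2)\Delta^2\le(8\theta^2s^2+2s^4)/(V+s^2)\le(8y+2)s^2$. Therefore
$$(V+s^2)e^{y'}\le e^y\{V+2s\theta\varphi+(4+8y)s^2\}.$$
The average of the left side is at least $\Psi(\theta+s\varphi)$. By (7) and $12e<33$, averaging proves (5).

To prove (6), the variational formula for relative entropy and (7) give
$$E_\eta y\le\mathrm{KL}(\eta\|\pi)+\log\mathbb Ee^y\le\mathrm{KL}(\eta\|\pi)+1.$$
Now use $(E_\eta\theta)^2\le VE_\eta y$ and $V\le\Psi(\theta)$.

### D.2 Proof of Lemma 4.3

Define a distribution $\eta_\ell$ on $\Omega_\ell$ as follows. Choose $h$ uniformly from $\{1,\dots,k\}$ and set $A=A_h$. Then draw independent signs $\omega_j$ with means $\beta^*_{h\ell j}/(C_12^{-\ell\alpha})$, which is possible by (2). With $a_\ell=c_0C_1k2^{-\ell\alpha}$,
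$$f^L(x)=\sum_{\ell\le L}a_\ell\,E_{\eta_\ell}\varphi_{\ell,x}.$$
Because the sets $A_h$ are distinct, $1+\mathrm{KL}(\eta_\ell\|\pi)\le\Lambda+d_\ell$. Put
$$D=\sum_{\ell\le L}\frac{a_\ell^2(\Lambda+d_\ell)}{4w_\ell}.$$

By (6), the inequality of arithmetic and geometric means, and repeated use of (5),
$$\sum_ts_tf^L(X_t)=\sum_\ell a_\ell E_{\eta_\ell}\theta_{\ell,n+1}\le\sum_\ell w_\ell\Psi(\theta_{\ell,n+1})+D\le\sum_t\{s_tu_t(X_t)+Ws_t^2\}+D.$$
The definition of $s_t$ gives the identity
$$s_t\{f^L(X_t)-u_t(X_t)\}-Ws_t^2=\frac{\{u_t(X_t)-f^L(X_t)\}^2-\{\widetilde Y_t-f^L(X_t)\}^2}{4W}.$$
Consequently
$$\sum_t\{u_t(X_t)-f^L(X_t)\}^2\le\sum_t\{\widetilde Y_t-f^L(X_t)\}^2+4WD.$$
Applying $(a+b)^2\le2a^2+2b^2$ on both sides to replace $f^L$ by $f$, we obtain
$$\sum_t\{u_t(X_t)-f(X_t)\}^2\le4\sum_t\{\widetilde Y_t-f(X_t)\}^2+8WD+6n\|f-f^L\|_\infty^2 .$$
By (3), the last term is at most $Ck^2n^{1-2\alpha/r}$.

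It remains to bound
$$D\le Ck^2\Big\{\Lambda\sum_{\ell\le L}\frac{2^{-2\ell\alpha}}{w_\ell}+\sum_{\ell\le L}\frac{2^{\ell(r-2\alpha)}}{w_\ell}\Big\}.$$
Since $w_\ell\ge(\ell+1)^{-2}$, the first sum is bounded, and so is the second when $\alpha>r/2$. When $\alpha<r/2$, the bound $w_\ell\ge(L-\ell+1)^{-2}$ shows that the second sum is at most $C2^{L(r-2\alpha)}\le Cn^{1-2\alpha/r}$. When $\alpha=r/2$, the bound $w_\ell\ge(L+1)^{-1}$ shows that it is at most $(L+1)^2$. ∎

### D.3 Proof of Theorem 4.4

The function $u_t$ depends only on the first $t-1$ observations, so it is independent of $X_t$. By convexity,
$$E\|\hat f-f\|_Q^2\le\frac1n\sum_tE\{u_t(X_t)-f(X_t)\}^2 .$$
Conditionally on the design and on the earlier outcomes, Lemma 4.2 gives
$$E\{\widetilde Y_t-f(X_t)\}^2\le33\sigma^2\kappa_t.$$
Take expectations in Lemma 4.3, apply Lemma 4.1 conditionally on the design, and divide by $n$. The resulting term $\sigma^2k\Lambda/n$ is at most $k^2\Lambda/n$. ∎

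## Appendix E. Proof of Theorem 5.1

For the upper bound, use Theorem 4.4 with $\bar\alpha=\alpha$ when $\Lambda\le n$. When $\Lambda>n$, the zero estimator has risk at most $k^2\le\rho$.

For the lower bound we treat the four terms separately. Each construction uses a single design $Q$ with uniform marginals.

### E.1 A form of Assouad's lemma

Suppose that for every sign vector $\omega$, some member $f_\omega$ of $\mathcal F(k,\alpha)$ equals $f_*+\sum_i\omega_i\psi_i$ almost surely under $Q$. Suppose the $\psi_i$ are nonzero and orthogonal in $L^2(Q)$, and each satisfies
$$\bar n\|\psi_i\|_Q^2\le1/4\qquad\text{or}\qquad n\,Q(\psi_i\ne0)\le1/2.\tag{8}$$
Then every estimator has maximum risk at least $\frac14\sum_i\|\psi_i\|_Q^2$.

This is a standard argument (Tsybakov, 2009, Chapter 2). Put $\hat\omega_i=\langle\hat f-f_*,\psi_i\rangle_Q/\|\psi_i\|_Q^2$. Bessel's inequality gives
$$\|\hat f-f_\omega\|_Q^2\ge\sum_i\|\psi_i\|_Q^2(\hat\omega_i-\omega_i)^2.$$
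Flipping $\omega_i$ changes the law of the sample by at most $1/2$ in total variation. This follows from Pinsker's inequality under the first condition in (8), and from a coupling under the second. For uniformly random $\omega$, we therefore have $E(\hat\omega_i-\omega_i)^2\ge1/4$.

### E.2 The first term

Fix a nonzero smooth function $\chi$ with compact support in $(0,1)$ and integral zero. For an integer $m\geq1$ and $i\in\{0,\dots,m-1\}^r$, define
$$\chi_{m,i}(z)=c_1m^{-\alpha}\prod_{a=1}^r\chi(mz_a-i_a).$$
These functions have disjoint supports. For a small enough constant $c_1$, every signed sum of them lies in $\mathcal H^\alpha$, and $\int\chi_{m,i}^2=c_2m^{-2\alpha-r}$ with $c_2\le1/4$.

Let $Q$ be uniform on $[0,1]^p$, and choose $k$ distinct $r$-element sets $A_h$. The functions $\chi_{m,i}(x_{A_h})$ are orthogonal, because $\chi$ has integral zero and each of two distinct sets contains a variable missing from the other. With $m=\lceil\bar n^{1/(2\alpha+r)}\rceil$, the first condition in (8) holds. Hence
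$$\mathcal R\ge ckm^{-2\alpha}\ge ck\bar n^{-\gamma}.$$

### E.3 The second and third terms

Divide the exposures into $r$ groups, each of size at least $\lfloor p/r\rfloor$. Let $Z$ be uniform on $[0,1]^r$, and let every exposure in group $a$ equal $Z_a$. Choose
$$k'=\min\{k,\lfloor p/r\rfloor^r\}\ge ck$$
distinct sets with one exposure from each group. Give all of them the same component, a signed sum of the $\chi_{m,i}$. Then $\psi_i=k'\chi_{m,i}(Z)$, and $\mathcal R\ge ck^2m^{-2\alpha}$ whenever (8) holds.

The choice $m=\lceil(k^2\bar n)^{1/(2\alpha+r)}\rceil$ satisfies the first condition and gives $\mathcal R\ge ck^2(k^2\bar n)^{-\gamma}$. The choice $m=\lceil(2n)^{1/r}\rceil$ satisfies the second and gives $\mathcal R\ge ck^2n^{-2\alpha/r}$.

### E.4 The fourth term

Let
$$M=\max\Big\{1,\Big\lfloor\log_2\frac{p}{rk^{1/r}}\Big\rfloor\Big\},\qquad s=\lfloor p/2^M\rfloor.$$
Since $P\le p^r$, we have $M\ge c\Lambda$.

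We also have $s\ge r$ and $\binom sr\ge ck$. Indeed, if the floor in the definition of $M$ is at least one, then $p/2^M\ge rk^{1/r}$, so $\binom sr\ge(s/r)^r\ge2^{-r}k$. Otherwise $s=\lfloor p/2\rfloor$, so $\binom sr\ge cP\ge ck$. Put $k'=\min\{k,\binom sr\}$.

Assign a separate group of $s$ exposures to each $\omega\in\{-1,1\}^M$. Let $Z$ be uniform on $[0,1]$. Independently, let $I\in\{0,\dots,M\}$ satisfy
$$\Pr(I=i)=\frac1{2\max\{n,M\}},\qquad 1\le i\le M.$$
An exposure in group $\omega$ equals $1-Z$ if $I\ge1$ and $\omega_I=-1$, and equals $Z$ otherwise. Exposures outside the groups equal $Z$. All marginals are uniform, and $(I,Z)$ is almost surely determined by $X$.

Define $f_\omega$ by choosing $k'$ distinct $r$-element subsets of group $\omega$. Give each subset the component $x_j-1/2$, where $j$ is one of its members. Almost surely,
$$f_\omega=k'(Z-\tfrac12)\Big(\mathbf 1\{I=0\}+\sum_{i=1}^M\omega_i\mathbf 1\{I=i\}\Big).$$
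The functions $\psi_i=k'(Z-\frac12)\mathbf 1\{I=i\}$ are orthogonal and satisfy the second condition in (8). Thus
$$\mathcal R\ge\frac{k'^2M}{96\max\{n,M\}}\ge ck^2\min\Big\{1,\frac\Lambda n\Big\}.$$
The largest of the four bounds is at least $c\rho$. ∎

## References

Antonelli, J., Mazumdar, M., Bellinger, D., Christiani, D. C., Wright, R., & Coull, B. A. 2017. Estimating the health effects of environmental mixtures using Bayesian semiparametric regression and sparsity inducing priors. arXiv:1711.11239.

Beran, R. 1977. Minimum Hellinger distance estimates for parametric models. *Annals of Statistics*, 5.

Bhattacharya, S., Fan, J., & Mukherjee, D. 2024. Deep neural networks for nonparametric interaction models with diverging dimension. *Annals of Statistics*, 52.

Cesa-Bianchi, N., Long, P. M., & Warmuth, M. K. 1996. Worst-case quadratic loss bounds for prediction using linear functions and gradient descent. *IEEE Transactions on Neural Networks*, 7.

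Chaudhuri, K., Freund, Y., & Hsu, D. 2009. A parameter-free hedging algorithm. *Advances in Neural Information Processing Systems*, 22.

Dalalyan, A., Ingster, Y., & Tsybakov, A. B. 2014. Statistical inference in compound functional models. *Probability Theory and Related Fields*, 158.

de Bruijn, N. G., van Ebbenhorst Tengbergen, C., & Kruyswijk, D. 1951. On the set of divisors of a number. *Nieuw Archief voor Wiskunde*, 23.

Donoho, D. L., & Johnstone, I. M. 1994. Ideal spatial adaptation by wavelet shrinkage. *Biometrika*, 81.

Ferrere, B., Gamboa, F., & Loubes, J.-M. 2026. Minimax additive regression under unknown dependent designs. arXiv:2609.39212.

Gaillard, P., & Gerchinovitz, S. 2015. A chaining algorithm for online nonparametric regression. *Conference on Learning Theory*.

Guedj, B., & Alquier, P. 2013. PAC-Bayesian estimation and prediction in sparse additive models. *Electronic Journal of Statistics*, 7.

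Kivinen, J., Warmuth, M. K., & Hassibi, B. 2006. The p-norm generalization of the LMS algorithm for adaptive filtering. *IEEE Transactions on Signal Processing*, 54.

Koltchinskii, V., & Yuan, M. 2010. Sparsity in multiple kernel learning. *Annals of Statistics*, 38.

Meier, L., van de Geer, S., & Bühlmann, P. 2009. High-dimensional additive modeling. *Annals of Statistics*, 37.

Rakhlin, A., Sridharan, K., & Tsybakov, A. B. 2017. Empirical entropy, minimax regret and minimax risk. *Bernoulli*, 23.

Raskutti, G., Wainwright, M. J., & Yu, B. 2012. Minimax-optimal rates for sparse additive models over kernel classes via convex programming. *Journal of Machine Learning Research*, 13.

Seeger, M. W., Kakade, S. M., & Foster, D. P. 2008. Information consistency of nonparametric Gaussian process methods. *IEEE Transactions on Information Theory*, 54.

Shamir, O. 2015. The sample complexity of learning linear predictors with the squared loss. *Journal of Machine Learning Research*, 16.

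Stone, C. J. 1985. Additive regression and other nonparametric models. *Annals of Statistics*, 13.

Stone, C. J. 1994. The use of polynomial splines and their tensor products in multivariate function estimation. *Annals of Statistics*, 22.

Suzuki, T. 2012. PAC-Bayesian bound for Gaussian process regression and multiple kernel additive model. *Conference on Learning Theory*.

Tan, Z., & Zhang, C.-H. 2019. Doubly penalized estimation in additive regression with high-dimensional data. *Annals of Statistics*, 47.

Tsybakov, A. B. 2009. *Introduction to Nonparametric Estimation*. Springer.

Yang, Yuhong, & Barron, A. 1999. Information-theoretic determination of minimax rates of convergence. *Annals of Statistics*, 27.

Yang, Yun, & Tokdar, S. T. 2015. Minimax-optimal nonparametric regression in high dimensions. *Annals of Statistics*, 43.
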